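\documentclass[12pt]{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathcal P}
\newcommand{\ep}{\epsilon}
\newcommand{\dd}{\,\mathrm d}

\title{Exponentially convergent Kirchhoff formulas on polyhedra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We consider the direct boundary integral equation for the scattering of a transient plane wave by a sound-soft polygon or polyhedron in $\R^d$, $d=2,3$. We show that on any finite time interval it can be solved with error $O(\exp(-bN^{1/(2d)}))$ by a space-time Galerkin method with $N$ piecewise polynomial unknowns. No convexity, nontrapping or general position assumption is made. One discrete density serves all incident profiles, so that a pulse of frequency $k$ is resolved to tolerance $\varepsilon$ with $O(\log^{2d}(k/\varepsilon))$ unknowns. The key step is a quantitative piecewise analyticity theorem for the wave propagator of a polyhedral domain.
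\end{abstract}

\section{Introduction}

This paper is about the number of unknowns that a boundary element method needs to compute the scattering of a short acoustic pulse by a sound-soft polygon or polyhedron. We use the direct integral equation that follows from Kirchhoff's formula, whose full discretization was analyzed by Banjai, Laliena and Sayas \cite{BLS}. We prove that a polylogarithmic number of unknowns, in both the frequency and the inverse of the tolerance, is enough. The obstacle can be nonconvex or disconnected, and it can trap rays.

The convergence theory of retarded integral equations goes back to the Galerkin methods of \cite{BH} and the Convolution Quadrature of \cite{Lub}. The estimates in \cite{BLS} are of order at most two in the time step and involve up to nine time derivatives of the data. Later work has lowered the regularity requirements \cite{HQSS}, raised the order in time \cite{BS,Rie}, and treated edge and corner singularities with graded meshes and $hp$ methods \cite{ADGS,GMOSS}. Recent adaptive and computational developments can be found in \cite{ADGG,Tau}. In the a priori theory of these methods, the mesh has to resolve the pulse wherever it passes. For a pulse of frequency $k$ and a fixed time interval, this takes at least of the order of $k^d$ space-time unknowns.

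The closest results to ours concern time-harmonic waves in the plane. Hybrid numerical-asymptotic methods need only polylogarithmically many unknowns for convex polygons \cite{CL,HLM} and for a restricted class of nonconvex ones \cite{CHLT}; see the survey \cite{CGLS}. We know of no such theorem for general polygons, or for a three-dimensional polyhedron. The obstruction is multiple diffraction. There are exact expansions in diffracted waves for polygons \cite{HT,KB}, and the location of singularities in domains with corners is understood \cite{Leb}. An approximation theorem, however, needs bounds for derivatives of all orders, which must remain valid where fronts touch each other, cross shadow boundaries, or run into edges and vertices.

We obtain these bounds without ever listing the diffracted waves. The ingredients are: (a) a class of piecewise analytic functions, which we call tame, that is closed under integration with respect to some of the variables; (b) an $hp$ approximation theorem for this class; (c) a passage from the wave equation in a cone to the wave equation on its spherical cross-section, and back; (d) finite speed of propagation and the functional equation of the cosine, which assemble local propagators into the global one; and (e) an energy estimate for a Galerkin method with an arbitrary space-time trial space.

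Several of these ideas have a history. Stability under integration is known for other classes of functions \cite{CM,Nil}. Our polydiscs are an elementary relative of the analytic charts of Yomdin \cite{Yom} and the complex cells of Binyamini and Novikov \cite{BN}. The meshes combine a cylindrical algebraic decomposition \cite{Col} with the geometric refinement of \cite{GB}, and the root estimate in Lemma \ref{lem:elim} is essentially due to Ostrowski \cite{Ost}. In (c) we use conical solutions as in \cite{KB}, the formula of Cheeger and Taylor \cite{CT}, and Ewald's splitting \cite{Ewa}. The energy argument in (e) is that of \cite{BH} with another weight; see \cite{JR}.

\paragraph{Foreword.} We write $\|\cdot\|_X$ and $\|\cdot\|_{1,X}$ for the norms of $L^2(X)$ and $H^1(X)$, and $\|\cdot\|_{\pm1/2,\Gamma}$ for those of $H^{\pm1/2}(\Gamma)$. The trace operator is $\gamma$, and angled brackets denote duality on $\Gamma$. A function of time is causal if it vanishes for $t<0$, and $\partial_t^{-1}$ is integration from $0$. A set is semialgebraic if it is a finite Boolean combination of sets defined by polynomial inequalities, and a function is semialgebraic if its graph is. We need two standard facts \cite{BCR}: a semialgebraic null set lies in the zero set of a nonzero polynomial, and a semialgebraic function is continuous outside such a set. Positive constants $C,c,b$ can depend on the geometry and the final time, but never on $p$, $\ep$ or the incident profile.

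\section{An integral formulation for plane waves}\label{sec:2}

Let $\Omega^-\subset\R^d$, $d=2$ or $3$, be a bounded open set whose boundary $\Gamma$ is Lipschitz and consists of finitely many flat polygonal faces (segments if $d=2$). Let $\Omega^+:=\R^d\setminus\overline{\Omega^-}$. We fix a final time $T$ and a unit vector $\mathbf e$, and choose the origin so that $\mathbf e\cdot x>0$ on $\overline{\Omega^-}$. Given a causal profile $f$, the incident wave is
\[
u^{\mathrm{inc}}(x,t):=f(t-\mathbf e\cdot x).
\]
The scattered wave $u_f$ is the causal solution of $\ddot u_f=\Delta u_f$ in $\Omega^+$ with $\gamma u_f=-\gamma u^{\mathrm{inc}}$. We extend it by $-u^{\mathrm{inc}}$ to $\Omega^-$.

For a causal density $\lambda$ with values in $H^{-1/2}(\Gamma)$, the retarded single layer potential $\mathcal S*\lambda$ is the causal solution $u$ of
\begin{equation}\label{eq:S}
(\ddot u,v)_{\R^d}+(\nabla u,\nabla v)_{\R^d}=\langle\lambda,\gamma v\rangle\qquad\forall v\in H^1(\R^d),
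\end{equation}
and $\mathcal V*\lambda:=\gamma(\mathcal S*\lambda)$. If $\lambda_f:=\partial_\nu^+(u_f+u^{\mathrm{inc}})$, Kirchhoff's formula for the total field gives
\begin{equation}\label{eq:bie}
u_f=-\mathcal S*\lambda_f,\qquad \mathcal V*\lambda_f=\gamma u^{\mathrm{inc}}.
\end{equation}
It is enough to solve this equation for the profile $f_0(t):=t_+^3/6$. We denote its density by $\lambda_0$ and the trace of its incident wave by $\varphi_0$. Since $f=f^{(4)}*f_0$, we have $\lambda_f=f^{(4)}*\lambda_0$.

We also need a representation in the volume. If $A_X$ is minus the Dirichlet Laplacian of an open set $X$, we write
\[
C_X(t):=\cos(tA_X^{1/2}),\qquad E_X(t):=\int_0^tC_X(t')\dd t'.
\]
Let $\chi\in\mathcal C^3(\R^d)$ be a compactly supported piecewise polynomial equal to one in the $(T+2)$-neighborhood of $\Omega^-$, and let
\begin{equation}\label{eq:w}
w(t):=C_{\Omega^+}(t)w_0+E_{\Omega^+}(t)w_1,\qquad w_0:=\chi u^{\mathrm{inc}}(0),\quad w_1:=\chi\dot u^{\mathrm{inc}}(0),
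\end{equation}
extended by zero to $\Omega^-$. For $|t|\le T+1$, finite speed of propagation shows that $u_f$ is the difference between $w$ and the free-space solution with the same initial data, and that $\lambda_f=\partial_\nu^+w$. Conservation of energy and causality then give
\begin{equation}\label{eq:energy}
\|\nabla u_f(t)\|_{\R^d}+\|\dot u_f(t)\|_{\R^d}\le C\|f\|_{H^1(0,T)},\qquad 0\le t\le T.
\end{equation}
For $f=f_0$, the data belong to $H^3\times H^2$ and vanish near $\Gamma$, so $w$ is a $\mathcal C^1$ function with values in the domain of $A_{\Omega^+}$. By Ne\v cas' theorem \cite[Theorem 4.24]{McL}, $\partial_\nu^+$ is bounded from this domain to $L^2(\Gamma)$. Therefore
\begin{equation}\label{eq:reg}
\lambda_0\in\mathcal C^1([-1,T+1];L^2(\Gamma)).
\end{equation}

\section{Discretization}\label{sec:3}

\subsection{The discrete spaces}

For $p\ge1$, let $S_p$ be the space of discontinuous piecewise polynomials of degree at most $p$ on the partition of $(0,1)$ with nodes $2^{-j}$ and $1-2^{-j}$, $j=1,\dots,p$. A \emph{cell} in $\R^n$ is the image of $(0,1)^n$ under a semialgebraic, real analytic diffeomorphism $\Phi$. A \emph{macro mesh} of $\Gamma\times(0,T)$ consists, for each face $F$, of finitely many disjoint cells that fill $F\times(0,T)\subset\R^d$ up to a null set. Given a macro mesh with $J$ cells, we define
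\[
X_p:=\{\mu:\Gamma\times(0,T)\to\R\ :\ \mu\circ\Phi\in S_p\otimes\cdots\otimes S_p\ \text{for every cell}\}.
\]
These are the usual $hp$ spaces on geometric meshes, and
\[
N:=\dim X_p=J\,(2p(p+1))^d.
\]

\subsection{The Galerkin scheme}

We look for $\lambda_{0,p}\in X_p$ such that
\begin{equation}\label{eq:gal}
\int_0^T(T-t)\langle\partial_t^{-1}\mu,\mathcal V*\lambda_{0,p}\rangle\dd t
=\int_0^T(T-t)\langle\partial_t^{-1}\mu,\varphi_0\rangle\dd t\qquad\forall\mu\in X_p.
\end{equation}
For any other profile we postprocess:
\[
\lambda_{f,p}:=f^{(4)}*\lambda_{0,p},\qquad u_{f,p}:=-\mathcal S*\lambda_{f,p}.
\]

\begin{theorem}\label{th:main}
There are a macro mesh and constants $C,b>0$, all depending only on $\Omega^-$, $\mathbf e$ and $T$, with the following property. For every $p\ge1$, problem \eqref{eq:gal} has a unique solution. For every causal $f\in H^6_{\mathrm{loc}}(\R)$ and $0\le t\le T$,
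\begin{multline}\label{eq:main}
\|(u_f-u_{f,p})(t)\|_{1,\R^d}+\|(\dot u_f-\dot u_{f,p})(t)\|_{\R^d}\\
+\|(\lambda_f-\lambda_{f,p})(t)\|_{-1/2,\Gamma}\le Ce^{-bp}\|f\|_{H^6(0,T)}.
\end{multline}
\end{theorem}

The macro mesh is obtained from the equations of the faces, $\mathbf e$ and $T$ by finitely many algebraic eliminations. Its construction uses no information about the solution.

For the last of the following consequences, we say that the obstacle has \emph{exponential local energy decay} if, for every ball $B$, the solutions of the homogeneous Dirichlet problem in $\Omega^+$ with initial data supported in $B$ satisfy
\[
\|\nabla w(t)\|_{B\cap\Omega^+}+\|\dot w(t)\|_{B\cap\Omega^+}\le C_Be^{-c_Bt}\big(\|\nabla w(0)\|_{\Omega^+}+\|\dot w(0)\|_{\Omega^+}\big).
\]
The classical example is a star-shaped obstacle in three dimensions \cite{LMP}.

\begin{corollary}\label{cor:main}
\begin{itemize}
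\item[(a)] Let $f(t)=F(kt)$, where $k\ge2$ and $F$ is causal and bounded together with its first six derivatives. For $0<\varepsilon<1$, the error in \eqref{eq:main} is below $\varepsilon$ with $N=O(\log^{2d}(k/\varepsilon))$ unknowns.
\item[(b)] Let $f\in H^\alpha_{\mathrm{loc}}(\R)$ be causal, with $0<\alpha<1$; it may have jumps. For suitable mollifications $f_p$ of $f$, we have $\|(u_f-u_{f_p,p})(t)\|_{\R^d}\le C_fe^{-c_\alpha p}$ on $[0,T]$.
\item[(c)] Let $d=3$ and assume exponential local energy decay. Let $U_k$ be the outgoing field scattered by the time-harmonic wave $e^{\imath k\mathbf e\cdot x}$. Given a ball $B$ and $\varepsilon>0$, there are $T$ and $C_\varepsilon$ such that, for every $k\ge2$, the solution of \eqref{eq:gal} with $N\le C_\varepsilon\log^6k$ unknowns yields an approximation $U_{k,p}$ satisfying
\[
k^{-1}\|\nabla(U_k-U_{k,p})\|_{B\cap\Omega^+}+\|U_k-U_{k,p}\|_{B\cap\Omega^+}\le\varepsilon.
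\]
\end{itemize}
\end{corollary}

Both results are proved in Section \ref{sec:6}, using the function class of Section \ref{sec:4} and the analysis of the propagator in Section \ref{sec:5}.

\section{Tame functions}\label{sec:4}

\subsection{Definitions}

Let $\mathbb D^\ell$ be the open unit polydisc of $\mathbb C^\ell$. A holomorphic function $g$ on $\mathbb D^\ell$ is \emph{$\eta$-steady} if
\[
|g(z)-g(0)|\le\eta|g(0)|\qquad\forall z\in\mathbb D^\ell.
\]
Let $\PP$ be a finite set of nonzero real polynomials in $n$ variables, let $Z(\PP)$ be the union of their zero sets, and let $0<\delta<1$. A \emph{$(\PP,\delta)$-disc} is a holomorphic map $\psi:\mathbb D^\ell\to\mathbb C^n$, with $\ell$ arbitrary, such that
\begin{itemize}
\item $\psi$ is real at real points, $\psi(0)\notin Z(\PP)$ and $|\psi-\psi(0)|\le\delta$;
\item $P\circ\psi$ is $\delta$-steady for every $P\in\PP$.
\end{itemize}
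For a function $g$ on $\R^n\setminus Z(\PP)$, we write $\|g\|_{\PP,\delta}\le B$ if, for every $(\PP,\delta)$-disc $\psi$, the function $g\circ\psi$ extends from $(-1,1)^\ell$ to a holomorphic function on $\mathbb D^\ell$ bounded by $B$. This implies that $g$ is real analytic off $Z(\PP)$ and that $|g|\le B$. The bound persists if we enlarge $\PP$ or decrease $\delta$.

A net of functions $(g_\ep)_{0<\ep\le1/2}$ is \emph{tame} if all the $g_\ep$ vanish outside one bounded set and
\[
\|g_\ep\|_{\PP,\delta}\le\ep^{-M},
\]
with $\PP$, $\delta$ and $M$ independent of $\ep$. Functions given on a bounded semialgebraic set are extended by zero. For instance, on $(-1,1)$ the net $\exp(-x^2/\ep^2)$ is tame, with $\PP=\{x,x\pm1\}$, whereas $\cos(x/\ep)$ is not.

\subsection{Elimination of a variable}

Let $\PP$ consist of polynomials in $(x,y)\in\R^n\times\R$, and let $R>0$. Regard the product of $y(y^2-R^2)$ and all the members of $\PP$ as a polynomial in $y$ over the field $\R(x)$, with roots $\zeta_i$. Let $m_1,m_2,\dots$ be the distinct elements among the midpoints $(\zeta_i+\zeta_j)/2$, where $i=j$ is allowed. The monic polynomials
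\[
\prod_i(y-m_i)\qquad\text{and}\qquad Q(u):=\prod_{i\ne j}(u-m_i+m_j)
\]
have coefficients in $\R(x)$. We define $\PP'$ as the set of numerators and denominators of their nonzero coefficients, together with the leading coefficients in $y$ of the members of $\PP$.

At a point $x\notin Z(\PP')$, the numbers $m_i(x)$ are distinct, because $Q(0)\ne0$. They include $0$, $\pm R$ and the roots of every $P(x,\cdot)$, $P\in\PP$. If $x$ is real, they also include the real parts of these roots.

\begin{lemma}\label{lem:elim}
Given $0<\delta<1$, there are $\delta',\eta\in(0,\delta)$ such that the following holds on every $(\PP',\delta')$-disc $\psi$.
\begin{itemize}
\item[(a)] The $m_i\circ\psi$ are holomorphic functions, and their differences are $\eta$-steady.
\item[(b)] Let $-R=\rho_0<\rho_1<\dots<\rho_L=R$ be those of them that lie in $[-R,R]$ at $z=0$. They have the same property, in the same order, at all real $z$. If $\tau$ is holomorphic and real at real points, $0<\tau(0)<1$, and both $\tau$ and $1-\tau$ are $\eta$-steady, then
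\[
z\mapsto\big(\psi,\ (1-\tau)\rho_{l-1}+\tau\rho_l\big)
\]
is a $(\PP,\delta)$-disc for $l=1,\dots,L$.
\end{itemize}
\end{lemma}

\begin{proof}
We first show that (a) holds for any prescribed $\eta$ if $\delta'$ is small. The $m_i$ are simple roots of a monic polynomial with holomorphic coefficients on a simply connected set, so they are holomorphic. At $z=0$, write
\[
Q(u)=\sum_{j=0}^Kq_ju^j=\prod_{j=1}^K(u-u_j).
\]
Let $0<\eta_0<1$ and suppose that $|u-u_j|\ge\eta_0|u_j|$ for all $j$. Then $|u|+|u_j|\le3|u-u_j|/\eta_0$, and hence
\[
|Q(u)|\ge(\eta_0/3)^K\prod_j(|u|+|u_j|)\ge(\eta_0/3)^K\sum_j|q_j||u|^j>0.
\]
If $\delta'$ is small, the coefficients of $Q$ are $\frac12(\eta_0/3)^K$-steady along $\psi$. The roots of $Q$ therefore stay in the union of the $K$ discs $|u-u_j|<\eta_0|u_j|$. By continuity, each difference $m_i-m_j$ stays in one connected component of this union. This gives (a) when $\eta_0$ is small in terms of $\eta$ and $K$.

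The first claim of (b) holds because distinct roots of a real polynomial can neither cross nor leave the real axis. Now let $y:=(1-\tau)\rho_{l-1}+\tau\rho_l$, and let $\zeta$ be zero or a root of a member of $\PP$ along $\psi$. The number $\mathrm{Re}\,\zeta(0)$ is one of the $m_i(\psi(0))$, so it is not in $(\rho_{l-1}(0),\rho_l(0))$. Suppose that $\mathrm{Re}\,\zeta(0)\le\rho_{l-1}(0)$; the other case is symmetric. In the decomposition
\[
y-\zeta=\tau(\rho_l-\rho_{l-1})+(\rho_{l-1}-\zeta),
\]
the two terms are $3\eta$-steady and $\eta$-steady, respectively. At $z=0$ each has modulus at most $|y(0)-\zeta(0)|$, which is not zero. Thus $y-\zeta$ is $4\eta$-steady. Taking $\zeta=0$ gives $|y-y(0)|\le4\eta R$. Each $P\in\PP$ is the product of its leading coefficient and factors $y-\zeta$, so (b) follows for small $\eta$ and $\delta'$.
\end{proof}

\subsection{Rules of calculus}

Sums and products of tame nets are tame, and so is $(g_{\ep^K})$ for any fixed $K\ge1$. The remaining rules are as follows.

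\begin{proposition}\label{prop:rules}
\begin{itemize}
\item[(a)] If $g$ is a semialgebraic function, there is $\PP$ with this property: for every $\eta>0$ there is $\delta$ such that $g\circ\psi$ has an $\eta$-steady holomorphic extension on every $(\PP,\delta)$-disc.
\item[(b)] Let $\Psi$ be a bounded semialgebraic map on a bounded set, which is a submersion outside a null set. If $(g_\ep)$ is tame, so is $(g_\ep\circ\Psi)$.
\item[(c)] If $(g_\ep(x,y))$ is tame, so is $\big(\int g_\ep(x,y)\dd y\big)$.
\end{itemize}
\end{proposition}

\begin{proof}
(a) Apply Lemma \ref{lem:elim} to a nonzero polynomial that vanishes on the graph of $g$. Add to the resulting family a polynomial that vanishes where $g$ is discontinuous. On the connected set $(-1,1)^\ell$, the continuous function $g\circ\psi$ must coincide with one of the $m_i\circ\psi$. Since $0$ is also one of them, it is $\eta$-steady.

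(b) Let $(\PP,\delta)$ belong to $(g_\ep)$. Apply (a) to the indicator function of the domain of $\Psi$, to the components of $\Psi$, and to $P\circ\Psi$ for $P\in\PP$. Add polynomials that vanish on the null sets $\{P\circ\Psi=0\}$. A sufficiently small disc for the resulting family either has its real points outside the domain of $\Psi$, or is mapped by $\Psi$ to a $(\PP,\delta)$-disc.

(c) We can assume that $y$ is a single variable and that $g_\ep=0$ for $|y|>R$. If $\psi$ is a $(\PP',\delta')$-disc and $z$ is real, then
\[
\int g_\ep(\psi(z),y)\dd y=\sum_{l=1}^L(\rho_l-\rho_{l-1})(z)\int_0^1g_\ep\big(\psi(z),(1-\tau)\rho_{l-1}(z)+\tau\rho_l(z)\big)\dd\tau.
\]
By Lemma \ref{lem:elim}(b) with constant $\tau$, the integrands extend holomorphically in $z$ and are bounded by $\|g_\ep\|_{\PP,\delta}$. So the right-hand side extends, and it is bounded by $4R\|g_\ep\|_{\PP,\delta}$.
\end{proof}

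A $\frac13$-steady function with $g(0)\ge0$ satisfies $\mathrm{Re}\,g\ge|g|/2$. By (a), the following nets are therefore tame on every bounded semialgebraic set: bounded semialgebraic functions, and $e^{-g/\ep^2}$ and $g/(1+\ep g)$ for semialgebraic $g\ge0$. In particular, the Gaussians
\[
G_\ep(x):=\ep^{-n}e^{-\pi|x|^2/\ep^2},\qquad x\in\R^n,
\]
and their derivatives are tame, also after an affine substitution. To regularize unbounded weights we will use
\begin{equation}\label{eq:trunc}
0\le g-\frac g{1+\ep g}\le\ep^{1/2}g^{3/2}\qquad(g\ge0).
\end{equation}

\subsection{Approximation}

\begin{proposition}\label{prop:hp}
Given $\PP$ and $R$, there are finitely many disjoint cells that avoid $Z(\PP)$ and fill $(-R,R)^n$ up to a null set, with the following property. For every $\delta$ there are $C,c>0$ such that, for every $g$, every $p\ge1$ and every one of the cells $K=\Phi((0,1)^n)$,
\[
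\inf\big\{\|g-\mu\|_K:\ \mu\circ\Phi\in S_p\otimes\cdots\otimes S_p\big\}\le Ce^{-cp}\|g\|_{\PP,\delta}.
\]
\end{proposition}

\begin{proof}
We argue by induction on $n$, starting from a point. Take a cell of the decomposition associated with $\PP'$, with parametrization $\Phi'$. On this cell, the $m_i$ that lie in $[-R,R]$ are analytic semialgebraic functions $\rho_0<\dots<\rho_L$. The cells above it are parametrized by
\[
\Phi(\tau',\tau_n):=\big(x,\ (1-\tau_n)\rho_{l-1}(x)+\tau_n\rho_l(x)\big),\qquad x=\Phi'(\tau').
\]
They avoid $Z(\PP)$, and the Jacobian determinant of $\Phi$ is at most $(2R)^n$. By induction and Lemma \ref{lem:elim}(b), there is $\eta>0$ such that, for every $\tau\in(0,1)^n$, the map
\[
z\mapsto\Phi\Big(\big(\tau_i+\eta\min\{\tau_i,1-\tau_i\}\,z_i\big)_{i=1}^n\Big)
\]
extends to a $(\PP,\delta)$-disc.

Consider a box of the geometric mesh that does not touch the boundary of $(0,1)^n$, and rescale it to the unit cube. Then $g\circ\Phi$ is holomorphic in the complex $\eta$-neighborhood of this cube and bounded there by $\|g\|_{\PP,\delta}$. By Bernstein's theorem, it is approximated uniformly within $Ce^{-cp}\|g\|_{\PP,\delta}$ by polynomials of degree $p$ in each variable. On the remaining boxes we take $\mu=0$. Their images have total measure at most $C2^{-p}$.
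\end{proof}

\section{The wave propagator of a polyhedral domain}\label{sec:5}

Let $X\subset\R^n$ be open and semialgebraic, and let $V$ be the space of functions in $H^1_0(X)$ that are supported in a given compact set. A family of operators $K(t):V\to L^2(X)$, with $t$ in a bounded interval, is \emph{tame} if there is a tame net of kernels $k_\ep(t,x,y)$ whose integral operators satisfy
\begin{equation}\label{eq:tameop}
\|K(t)v-k_\ep(t)v\|_X\le\ep\|v\|_{1,X}\qquad\forall v\in V,\ \text{for almost all }t.
\end{equation}
A bound $C\ep^c$ is equally good, since we can replace $\ep$ by a power of $\ep$. We call the domain $X$ \emph{tame} if $C_X(t)$ is tame for every bounded interval and every compact set. This property is invariant under rigid motions.

\begin{theorem}\label{th:prop}
The domain $\Omega^+$ is tame.
\end{theorem}

The proof takes up the rest of this section. It proceeds from the simplest local models of $\Omega^+$ to the cones at its vertices.

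\subsection{Composition and smoothing}

\begin{lemma}\label{lem:comp}
Let $K_1$ and $K_2$ be tame on $V_1$ and $V_2$, and assume that $K_2(t):V_2\to V_1$ is uniformly bounded. Then $K_1(t)K_2(t)$ is tame.
\end{lemma}

\begin{proof}
We have
\[
K_1K_2-k_{1,\ep}k_{2,\ep'}=(K_1-k_{1,\ep})K_2+k_{1,\ep}(K_2-k_{2,\ep'}).
\]
The norm of $k_{1,\ep}(t)$ in $L^2$ is at most $C\ep^{-M}$, so the choice $\ep'=\ep^{M+1}$ gives an error $C\ep$. The kernel of $k_{1,\ep}k_{2,\ep'}$ is tame by Proposition \ref{prop:rules}(c).
\end{proof}

\begin{lemma}\label{lem:smooth}
Let $I$ be a bounded open interval. Assume that the functions $K(t)v\in H^1_0(X)$, for $t\in I$ and $v\in V$, are supported in a fixed ball, and that
\[
\|K(t)v\|_{1,X}+\|\dot K(t)v\|_X\le C\|v\|_{1,X}.
\]
Let $\widetilde K$ be either $K$ or a primitive $\int_{t_0}^tK$. If a tame net satisfies
\[
\|(\widetilde K-k_\ep)v\|_{L^1(I\times X)}\le C\ep^c\|v\|_{1,X},
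\]
then $K$ is tame on compact subintervals of $I$.
\end{lemma}

\begin{proof}
Extend $\widetilde Kv$ by zero outside $I\times X$. Convolve it in $(t,x)$ with $G_\ep$ in the first case and with $\partial_tG_\ep$ in the second. The result differs from $K(t)v$ by at most $C\ep\|v\|_{1,X}$ in $L^2(X)$, uniformly on compact subintervals. Indeed, the contributions of the ends of $I$ are exponentially small.

The convolution kernel is bounded by $C\ep^{-n-2}$. Replacing $\widetilde K$ by $k_{\ep'}$, with $\ep'$ a large power of $\ep$, therefore adds an error $C\ep\|v\|_{1,X}$ on the fixed ball. The resulting kernel, restricted to that ball, is tame by Proposition \ref{prop:rules}(c).
\end{proof}

\subsection{Products and localization}

\begin{lemma}\label{lem:prod}
The line and the half-line are tame. If $X$ is tame, so is $X\times\R$.
\end{lemma}

\begin{proof}
On the line, the kernel $\frac12(G_\ep(x-y+t)+G_\ep(x-y-t))$ satisfies \eqref{eq:tameop} with a bound $C\ep$, after restriction to a large bounded set. The half-line follows by odd reflection.

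Poisson's formula in two dimensions and the spectral theorem give
\[
E_{X\times\R}(t)=\frac t{2\pi}\int_{|w|<1}\frac{C_X(tw_1)\otimes C_\R(tw_2)}{\sqrt{1-|w|^2}}\dd w.
\]
We approximate the tensor product as in the proof of Lemma \ref{lem:comp}. We regularize the weight with \eqref{eq:trunc}, noting that $(1-|w|^2)^{-3/4}$ is integrable. By Proposition \ref{prop:rules}, this produces a tame approximation of $E_{X\times\R}$. Lemma \ref{lem:smooth} then applies to $K=C_{X\times\R}$.
\end{proof}

\begin{lemma}\label{lem:patch}
Let $D\subset\overline X$ be compact, and suppose that $X$ coincides with a tame domain near each point of $D$. Then $C_X(t)$ is tame, for small $|t|$, on functions supported in $D$. If the hypothesis holds at every point of $\overline X$, then $X$ is tame.
\end{lemma}

\begin{proof}
Choose finitely many balls $B(x_i,r_i)$ in which $X$ coincides with tame domains $X_i$. Choose Lipschitz semialgebraic functions $\chi_i$, supported in $B(x_i,r_i/2)$, with sum one on $D$. For $|t|<\min r_i/2$, finite speed of propagation gives
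\[
C_X(t)v=\sum_iC_{X_i}(t)(\chi_iv).
\]
This proves the first statement.

For the second, use $C_X(t)=T_m(C_X(t/m))$, where $T_m$ is the Chebyshev polynomial of a large odd degree $m$, which has no constant term. The powers $C_X(t/m)^j$, $j\le m$, are bounded in $H^1_0(X)$ and enlarge supports by at most $|t|$. So Lemma \ref{lem:comp} applies.
\end{proof}

\subsection{The cross-section of a cone}\label{sec:link}

In the next three subsections, $X=\{r\theta:r>0,\ \theta\in Y\}$ is a polyhedral cone in $\R^n$, $n=2$ or $3$, with Lipschitz boundary. We assume that $X$ \emph{coincides with a tame domain near every point of $\overline X\setminus\{0\}$}, and we will prove that $X$ is tame.

The cross-section $Y$ is an arc or a spherical polygon. We identify it with a bounded semialgebraic subset of $\R^{n-1}$ by stereographic projection from a point outside $\overline Y$. The surface measure has a positive rational density in these coordinates, so the definition \eqref{eq:tameop} and Lemmas \ref{lem:comp} and \ref{lem:smooth} apply on $Y$, with $V=H^1_0(Y)$. Let $A_Y$ be minus the Dirichlet Laplace--Beltrami operator, and let
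\[
a:=\frac{n-2}2,\qquad\Lambda:=(A_Y+a^2)^{1/2}.
\]
We denote the eigenvalues of $\Lambda$ by $\omega_j>0$ and its orthonormal eigenfunctions by $\phi_j$. Families that depend on an angle $\beta\in[-\pi,\pi]$ will be parametrized by $\sigma=\tan(\beta/4)$. Then $\sin\beta$, $\cos\beta$, $\mathrm d\beta/\mathrm d\sigma$ and the substitution $\beta\mapsto\beta/m$ are all semialgebraic.

\begin{lemma}\label{lem:link}
The family $\cos\beta\Lambda$, $|\beta|\le\pi$, is tame.
\end{lemma}

\begin{proof}
Let $g\in H^1_0(Y)$. The function
\[
u(t,r\theta):=r^{-a}\big(\cos(\Lambda\arcsin(t/r))\,g\big)(\theta)
\]
solves the Dirichlet problem for the wave equation in $\{|t|<r\}$, with initial data $(r^{-a}g,0)$. Indeed, for $g=\phi_j$ and $u=r^{-a}h(t/r)\phi_j$, the wave equation reduces to Chebyshev's equation
\[
(1-s^2)h''-sh'+\omega_j^2h=0.
\]
Let $v:=\vartheta(r)r^{-a}g$, where $\vartheta$ is continuous, piecewise linear, equal to one on $[\frac12,3]$ and supported in $[\frac14,4]$. By finite speed of propagation, $C_X(t)v=u(t)$ for $1<r<2$ and $|t|<\frac12$. Hence, for small $|\beta|$,
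\[
(\cos\beta\Lambda)g=\int_1^2r^a\,\big(C_X(r\sin\beta)v\big)(r\,\cdot\,)\dd r.
\]
By the first part of Lemma \ref{lem:patch}, we can replace $C_X$ by a tame kernel in this formula. The kernel obtained on $Y$ is tame by Proposition \ref{prop:rules}(b,c). The change of variables $(\beta,r)\mapsto(r\sin\beta,r)$ shows that the error is at most $C\ep\|g\|_{1,Y}$ in $L^1(\mathrm d\beta\,\mathrm d\theta)$. By Lemma \ref{lem:smooth}, $\cos\beta\Lambda$ is tame for small $|\beta|$. The identity $\cos\beta\Lambda=T_m(\cos(\beta\Lambda/m))$ and Lemma \ref{lem:comp} extend this to $|\beta|\le\pi$.
\end{proof}

\subsection{The wave diffracted by the tip}

The tip of the cone acts through a nonlocal operator on $Y$. We will split it into a part that involves $\cos\beta\Lambda$ for bounded $\beta$ and a part that involves only logarithmically large eigenvalues.

\begin{lemma}\label{lem:eig}
There are $\PP$, $\delta$ and functions $\phi_{j,\ep}$ such that, for all $j$ and $\ep$,
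\[
\|\phi_{j,\ep}\|_{\PP,\delta}\le C2^{\omega_j}\ep^{-1},\qquad\|\phi_j-\phi_{j,\ep}\|_Y\le C\omega_j\ep^{1/4}.
\]
\end{lemma}

\begin{proof}
Let $\varrho(\theta)$ be the distance in $\R^n$ from $\theta$ to the set of vertices of $Y$. If $n=2$ or there are no vertices, let $\varrho:=1$. The function $r^{\omega_j-a}\phi_j$ is harmonic in $X$ and vanishes on $\partial X$. Its $L^2$ norm on $\{\frac12<r<\frac32\}$ is at most $C2^{\omega_j}$.

For $\theta\in Y$, the ball $B(\theta,c\varrho(\theta))$ meets at most one face of $X$. By odd reflection, our function extends harmonically to this ball. It therefore extends holomorphically to a complex ball of radius $c'\varrho(\theta)$, where it is bounded by $C2^{\omega_j}\varrho(\theta)^{-n/2}$.

Apply Proposition \ref{prop:rules}(a) to the indicator function of $Y$, to $\varrho$, and to the Cartesian components of $\theta$ and of $\theta-\theta_*$ for each vertex $\theta_*$. Small discs for the resulting family stay in the complex balls just described. The function
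\[
\phi_{j,\ep}:=\phi_j\,\frac{\varrho^2}{\varrho^2+\ep}
\]
then satisfies the first bound. The second follows from H\"older's inequality, since $\|\phi_j\|_{L^4(Y)}\le C\omega_j$ and $\|\ep/(\varrho^2+\ep)\|_{L^4(Y)}\le C\ep^{1/4}$.
\end{proof}

\begin{lemma}\label{lem:diff}
The family $q^\Lambda\sin\pi\Lambda$, $0<q<1$, is tame.
\end{lemma}

\begin{proof}
\textbf{1.} Let $L:=2\log(1/\ep)$ and $\xi>0$. In the subordination formula
\[
e^{-\xi\Lambda}=\frac\xi{2\sqrt\pi}\int_0^\infty s^{-3/2}e^{-\xi^2/(4s)}e^{-s\Lambda^2}\dd s,
\]
we split the integral at $s=1/L$. For $s<1/L$ we insert
\[
e^{-s\Lambda^2}=(4\pi s)^{-1/2}\int_\R e^{-\beta^2/(4s)}\cos\beta\Lambda\dd\beta.
\]
This gives
\begin{equation}\label{eq:ewald}
e^{-\xi\Lambda}=\int_\R\frac{\xi\,e^{-L(\xi^2+\beta^2)/4}}{\pi(\xi^2+\beta^2)}\cos\beta\Lambda\dd\beta+\sum_jc_j(\xi)\,\phi_j\otimes\phi_j,
\end{equation}
where
\[
c_j(\xi):=\frac\xi{2\sqrt\pi}\int_{1/L}^\infty s^{-3/2}e^{-\xi^2/(4s)-s\omega_j^2}\dd s\le e^{-\omega_j^2/L}.
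\]
Discarding $|\beta|>2$ and $\omega_j>L$ changes \eqref{eq:ewald} by at most $2e^{-L}=2\ep^2$ in the operator norm of $L^2(Y)$. The remaining sum has $O(L^2)$ terms, and $2^{\omega_j}\le\ep^{-2}$ in each of them.

\textbf{2.} Take $\xi=-\log q+i\ep$, where $i\in\{1,2\}$. On discs where $q$, $1-q$ and $\sigma$ are $\eta$-steady, both $\xi$ and $\beta=4\arctan\sigma$ are $C\eta$-steady. For small $\eta$, the numbers $\xi^2$ and $\beta^2$ thus stay in the sector $|\arg|\le\pi/4$. Consequently, the weight in \eqref{eq:ewald} is holomorphic and bounded by $C/\ep$ on these discs, and the $c_j(\xi)$ are holomorphic and uniformly bounded.

Now replace $\cos\beta\Lambda$ and $\phi_j$ by the approximations of Lemmas \ref{lem:link} and \ref{lem:eig}, taken at a large fixed power of $\ep$. We obtain tame kernels, with parameter $q$, that approximate $q^\Lambda e^{-i\ep\Lambda}$ within $C\ep^2$ as operators from $H^1_0(Y)$ to $L^2(Y)$.

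\textbf{3.} The operator $S:=\Lambda^{-1}\sin\pi\Lambda=\int_0^\pi\cos\beta\Lambda\dd\beta$ is tame and bounded in $H^1_0(Y)$. For $\omega>0$,
\[
\Big|1-\frac{e^{-\ep\omega}-e^{-2\ep\omega}}{\ep\omega}\Big|\le2\ep\omega.
\]
Therefore $\ep^{-1}q^\Lambda(e^{-\ep\Lambda}-e^{-2\ep\Lambda})S$ approximates $q^\Lambda\sin\pi\Lambda$ within $C\ep$ from $H^1_0(Y)$ to $L^2(Y)$. By Step 2, the factor in front of $S$ is within $C\ep$ of a tame kernel. The argument of Lemma \ref{lem:comp} finishes the proof.
\end{proof}

\subsection{The propagator of a cone}

We use the formula of Cheeger and Taylor \cite{CT}. For $t>0$ and $v\in L^2(X)$ with bounded support, it reads
\begin{multline}\label{eq:CT}
(E_X(t)v)(r\,\cdot\,)=\frac1\pi\int_0^\infty\Big(\int_0^\pi W_1\cos\beta\Lambda\dd\beta\\
-\int_0^1W_2\,q^\Lambda\sin\pi\Lambda\dd q\Big)v(r'\,\cdot\,)\,r'^{\,n-1}\dd r',
\end{multline}
where
\begin{align*}
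W_1&:=(rr')^{-a}\big(t^2-r^2-r'^2+2rr'\cos\beta\big)_+^{-1/2},\\
W_2&:=(rr')^{-a}q^{-1}\big(t^2-r^2-r'^2-rr'(q+q^{-1})\big)_+^{-1/2}.
\end{align*}
Here $x_+^{-1/2}:=0$ for $x\le0$. The formula is an identity for Bessel operators, one for each $\omega_j$, so it needs no smoothness of $Y$. It can be checked by inserting Schl\"afli's integral for $I_{\omega_j}$ into the radial heat kernel $(2s)^{-1}e^{-(r^2+r'^2)/(4s)}I_{\omega_j}(rr'/(2s))$ and comparing resolvents.

\begin{proposition}\label{prop:cone}
Under the hypothesis of Section \ref{sec:link}, the cone $X$ is tame.
\end{proposition}

\begin{proof}
We can restrict $t$, $r$ and $r'$ to a bounded range. In \eqref{eq:CT}, replace the two operator families by the tame kernels of Lemmas \ref{lem:link} and \ref{lem:diff}. Replace also each semialgebraic weight $W_i$ by $W_i/(1+\ep W_i)$. By Proposition \ref{prop:rules}, the result is an integral operator with a tame kernel $k_\ep(t,x,y)$, where $x=r\theta$ and $y=r'\theta'$.

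To bound the error, note that $\int_\rho^\infty(t^2-\rho^2)^{-3/4}\dd t=C\rho^{-1/2}$, and that $\rho\ge|r-r'|$ in both weights. Note also that $q\ge crr'$ on the support of $W_2$. Hence
\[
\iint W_1^{3/2}\dd\beta\dd t+\iint W_2^{3/2}\dd q\dd t\le C(rr')^{-3a/2-1/2}|r-r'|^{-1/2}.
\]
In the bounded range we have $W_i\le CW_i^{3/2}$. Using \eqref{eq:trunc} and $n-1=2a+1$, we find that the $L^1$ norm of $(E_X-k_\ep)v$ in $(t,x)$ is at most
\[
C\ep^{1/2}\iint(rr')^{(a+1)/2}|r-r'|^{-1/2}\|v(r'\,\cdot\,)\|_{1,Y}\dd r\dd r'.
\]
The integral in $r$ is bounded. Since $r'^{-a}$ is integrable, the Cauchy--Schwarz inequality bounds the whole expression by $C\ep^{1/2}\|v\|_{1,X}$. Negative times follow because $E_X$ is odd. Lemma \ref{lem:smooth} now shows that $C_X$ is tame.
\end{proof}

\subsection{Proof of Theorem \ref{th:prop}}

Whole spaces and half-spaces are tame by Lemma \ref{lem:prod}. Away from its tip, a planar sector coincides locally with a plane or a half-plane, so it is tame by Proposition \ref{prop:cone}. Wedges in $\R^3$ are then tame by Lemma \ref{lem:prod}. Away from its tip, a polyhedral cone in $\R^3$ coincides locally with the whole space, a half-space or a wedge, so it is tame by Proposition \ref{prop:cone} again. Near each point of its closure, $\Omega^+$ coincides with one of these domains. Lemma \ref{lem:patch} concludes the proof. \qed

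\section{Analysis of the Galerkin scheme}\label{sec:6}

\subsection{Approximation of the density}

\begin{proposition}\label{prop:dens}
There is a macro mesh such that
\[
\inf_{\mu\in X_p}\|\lambda_0-\mu\|_{L^2(0,T;H^{-1/2}(\Gamma))}\le Ce^{-bp}\qquad\forall p\ge1.
\]
\end{proposition}

\begin{proof}
\textbf{1.} Let $I:=(-1,T+1)$, and let $w$ be given by \eqref{eq:w} with $f=f_0$. Its initial data are bounded semialgebraic functions with compact support. By Theorem \ref{th:prop} and Proposition \ref{prop:rules}(c), there is a tame net with
\[
\|w-w_\ep\|_{L^2(\R^d\times I)}\le\ep.
\]
Let $\Box:=\partial_t^2-\Delta$, and let $G_\ep$ be the Gaussian in $d+1$ variables. For $y\in\Gamma$ and $0<t<T$, define
\[
\lambda^\ep(y,t):=-\ep\int_I\int_{\R^d}(\Box G_\ep)(y-x,t-t')\,w_{\ep^{d+3}}(x,t')\dd x\dd t'.
\]
This net is tame on $F\times(0,T)$ for every face $F$.

\textbf{2.} Since $|\ep\Box G_\ep|\le C\ep^{-d-2}$, replacing $w_{\ep^{d+3}}$ by $w$ changes $\lambda^\ep$ by $O(\ep)$, uniformly. In $\R^d\times I$ we have $\Box w=-\lambda_0\delta_\Gamma$. Integrating by parts and using \eqref{eq:reg} to remove the convolution in time, we obtain
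\[
\|\lambda^\ep(t)-M_\ep\lambda_0(t)\|_\Gamma\le C\ep,\qquad
M_\ep\phi(y):=\ep^{1-d}\int_\Gamma e^{-\pi|y-y'|^2/\ep^2}\phi(y')\dd\Gamma(y').
\]
The operators $M_\ep$ are symmetric and uniformly bounded in $L^2(\Gamma)$. Their kernels are at most $C\ep|y-y'|^{-d}$, so the Slobodeckij form of the $H^{1/2}$ norm gives
\[
\|M_\ep\phi-(M_\ep1)\phi\|_\Gamma\le C\ep^{1/2}\|\phi\|_{1/2,\Gamma}.
\]
If $\Sigma$ is the union of the boundaries of the faces, then
\[
|M_\ep1-1|\le C\exp(-c\,\mathrm{dist}(\cdot,\Sigma)^2/\ep^2).
\]
The $L^4(\Gamma)$ norm of this function is at most $C\ep^{1/4}$. As $H^{1/2}(\Gamma)\subset L^4(\Gamma)$, it follows that $\|M_\ep\phi-\phi\|_\Gamma\le C\ep^{1/4}\|\phi\|_{1/2,\Gamma}$. By duality and \eqref{eq:reg},
\[
\|\lambda^\ep(t)-\lambda_0(t)\|_{-1/2,\Gamma}\le C\ep^{1/4},\qquad 0<t<T.
\]

\textbf{3.} For each face $F$, take the family $\PP$ of the net $\lambda^\ep$, and add the linear polynomials that define the boundary of $F\times(0,T)$. Apply Proposition \ref{prop:hp} and keep the cells contained in $F\times(0,T)$. The macro mesh obtained in this way depends on neither $\ep$ nor $p$, and
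\[
\inf_{\mu\in X_p}\|\lambda_0-\mu\|_{L^2(0,T;H^{-1/2}(\Gamma))}\le C\ep^{1/4}+C\ep^{-M}e^{-cp}.
\]
The choice $\ep=\frac12\exp(-cp/(M+\frac14))$ proves the result.
\end{proof}

\subsection{Proof of Theorem \ref{th:main}}

For $\lambda\in L^2(0,T;H^{-1/2}(\Gamma))$, let $z_\lambda:=\mathcal S*\partial_t^{-1}\lambda$. By the standard energy estimate for \eqref{eq:S} (see \cite{BS,HQSS}), the map $\lambda\mapsto z_\lambda$ is bounded into $\mathcal C([0,T];H^1(\R^d))\cap\mathcal C^1([0,T];L^2(\R^d))$. Since $\mathcal V*\lambda=\partial_t\gamma z_\lambda$, an integration by parts shows that the bilinear form in \eqref{eq:gal} is
\[
\mathcal B(\lambda,\mu):=\int_0^T\big\langle\partial_t^{-1}\mu-(T-t)\mu,\ \gamma z_\lambda\big\rangle\dd t.
\]
This expression is defined for all $\lambda,\mu\in L^2(0,T;H^{-1/2}(\Gamma))$.

Let $\mathcal E:=\frac12(\|\dot z_\lambda\|_{\R^d}^2+\|\nabla z_\lambda\|_{\R^d}^2)$. For smooth causal $\lambda$, we have $\dot{\mathcal E}=\langle\partial_t^{-1}\lambda,\mathcal V*\lambda\rangle$, and hence $\mathcal B(\lambda,\lambda)=\int_0^T\mathcal E\dd t$. By density this identity holds in general. Using $z_\lambda(0)=0$ and the trace theorem, and writing $Q_T:=\R^d\times(0,T)$, we obtain
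\[
\mathcal B(\lambda,\lambda)\ge c\|z_\lambda\|_{1,Q_T}^2,\qquad
|\mathcal B(\lambda,\mu)|\le C\|z_\lambda\|_{1,Q_T}\|\mu\|_{L^2(0,T;H^{-1/2}(\Gamma))}.
\]
By \eqref{eq:S}, $z_\lambda=0$ implies $\lambda=0$. Thus \eqref{eq:gal} is uniquely solvable.

Let $e:=\lambda_0-\lambda_{0,p}$. Galerkin orthogonality gives $\mathcal B(e,e)=\mathcal B(e,\lambda_0-\mu)$ for all $\mu\in X_p$. With the macro mesh of Proposition \ref{prop:dens}, it follows that
\[
\|z_e\|_{1,Q_T}\le Ce^{-bp}.
\]
For a general profile, the error in the field and its derivatives are
\[
u_f-u_{f,p}=-f^{(5)}*z_e,\qquad\dot u_f-\dot u_{f,p}=-f^{(5)}*\dot z_e,\qquad\ddot u_f-\ddot u_{f,p}=-f^{(6)}*\dot z_e.
\]
The Cauchy--Schwarz inequality in time bounds the first in $H^1(\R^d)$, and the other two in $L^2(\R^d)$, by $Ce^{-bp}\|f\|_{H^6(0,T)}$. The bound for $\lambda_f-\lambda_{f,p}$ then follows from \eqref{eq:S} and a lifting of the trace. \qed

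\subsection{Proof of Corollary \ref{cor:main}}

Part (a) follows from $\|f\|_{H^6(0,T)}\le Ck^6$.

For (b), applying \eqref{eq:energy} to $\partial_t^{-1}f$ gives $\|u_f(t)\|_{\R^d}\le C\|f\|_{L^2(0,T)}$. Let $f_p$ be a causal mollification of $f$ at scale $\eta$. Then the error is at most $C_f(\eta^\alpha+\eta^{-6}e^{-bp})$, and we take $\eta=\exp(-bp/(6+\alpha))$.

For (c), let $f(t)=\vartheta(t)e^{-\imath kt}$, where $\vartheta\in\mathcal C^\infty_c(0,1)$ has unit integral. After a time that does not depend on $k$, the incident pulse has left the obstacle. From then on, $u_f$ solves the homogeneous Dirichlet problem. Its initial data are supported in a fixed ball, and their energy norm is at most $Ck$ by \eqref{eq:energy}. Local energy decay and Poincar\'e's inequality give, with constants that do not depend on the final time,
\[
\|u_f(t)\|_{1,B\cap\Omega^+}+\|\dot u_f(t)\|_{B\cap\Omega^+}\le Cke^{-ct}.
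\]
By the limiting absorption principle, $U_k=\int_0^\infty e^{\imath kt}u_f(t)\dd t$. We define
\[
U_{k,p}:=\int_0^Te^{\imath kt}u_{f,p}(t)\dd t.
\]
The omitted tail $\int_T^\infty e^{\imath kt}u_f\dd t$ has gradient bounded by $Cke^{-cT}$. One integration by parts bounds its $L^2$ norm by $Ce^{-cT}$. The error in (c) is therefore at most $Ce^{-cT}+C_Tk^6e^{-b_Tp}$. We first choose $T$, and then $p=O(\log k)$. \qed

\section{Final comments}

Theorem \ref{th:main} shows that, for polygons and polyhedra, the number of boundary unknowns in a transient scattering problem need not grow like a power of the frequency or of the inverse tolerance. Longer times and more complicated obstacles affect the constants and the number of macro cells, but not the exponent $2d$. Degenerate configurations, such as aligned vertices, grazing incidence or tangent fronts, need no separate treatment, because Lemma \ref{lem:elim} makes no genericity assumption.

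The result has clear limits. It counts unknowns, and we have not analyzed the cost of computing the Galerkin matrix or its conditioning. The scheme \eqref{eq:gal} is global in time. The repeated eliminations produce many more polynomials than there are physical wave fronts, and our proof gives very large constants that grow quickly with $T$. For the same reason, Corollary \ref{cor:main}(c) is polylogarithmic in $k$ for each fixed tolerance, but says nothing useful about the dependence on that tolerance.

A practical method would build the macro mesh from the true fronts and shadow boundaries only. Whether this smaller mesh gives the same rate is an open question. So is the case of curved obstacles, for which the homogeneous local models of Section \ref{sec:5} are not available.

\end{document}
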